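\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[theo]{Definition}
\newtheorem{ex}[theo]{Example}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\newtheorem*{genref}{General References}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\fX}{\mathfrak{X}}

\begin{document}

\title[Hilbert spaces for $C_2$-cofinite VOAs and Segal's axioms]{Hilbert spaces for $C_2$-cofinite vertex operator algebras and Segal's axioms}
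\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every module over a $C_2$-cofinite vertex operator algebra of CFT type has a scalar product for which all conformal blocks, on Riemann surfaces of any genus with analytically parametrized boundary, are trace class operators. The scalar product is canonical up to factors which are subexponential in the energy, and no unitarity is assumed. It follows that every strongly rational vertex operator algebra defines a weakly conformal field theory in the sense of Segal on Hilbert spaces, and that every holomorphic one defines a chiral Segal conformal field theory. In the unitary case the invariant scalar products can be used. In particular, the Moonshine vertex operator algebra and the other 70 members of the Schellekens list define unitary Segal theories in all genera.
\end{abstract}

\tableofcontents

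\section{Introduction}

A two-dimensional conformal field theory (CFT) in the sense of Segal \cite{Seg04} attaches a Hilbert space to the circle and a trace class operator to each Riemann surface with parametrized boundary. Sewing surfaces has to correspond to composing operators and taking traces. For a chiral theory one allows finitely many Hilbert spaces and a finite dimensional space of operators for each surface, and the resulting structure is called a weakly conformal field theory. These axioms go back to the 1980s, but they have been verified in all genera only for special models, such as the free fermion \cite{Ten17}, lattice theories \cite{Pos12} and Liouville theory \cite{GKRV21}. Vertex operator algebras (VOAs), on the other hand, provide a very large supply of chiral CFTs. To construct Segal's structure from them is one of the basic problems of the subject, see e.g.\ \cite{Hua17} and \cite[Section 1]{CC26}.

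For strongly rational VOAs the algebraic side of this problem is now understood. Conformal blocks form vector bundles and factorize \cite{DGT24}, and the series obtained by sewing them converge \cite{Gui24}, see also \cite{GZ24} for $C_2$-cofinite VOAs. These results concern the values of conformal blocks on vectors of finite energy. They do not provide a topology on the modules in which the blocks are continuous, and this is what the axioms require.

Two ways of producing a topology have been considered. Huang constructed locally convex completions of VOAs and their modules on which genus zero surfaces act \cite{Hua99,Hua03}. The other way is to start from an invariant scalar product, i.e.\ from a unitary VOA \cite{DL14,CKLW18}. Much progress has been made in this direction. Carpi, Gaudio, Giorgetti and Hillier proved that simple CFT type extensions of completely unitary VOAs are unitary, and deduced the unitarity of the Schellekens list \cite{CGGH23}. The modules of a unitary strongly rational VOA are now known to be unitary \cite{OAI26}. Henriques and Tener obtained bounded operators for all genus zero multidisc embeddings from an arbitrary conformal net \cite{HT26a}, see also the sequel \cite{HT26b}. However, many rational VOAs, for instance most minimal models, have no invariant scalar product. Even for holomorphic VOAs it is not known whether one always exists.

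In this paper we show that the Hilbert spaces exist without any positivity assumption. Let $V$ be a $C_2$-cofinite VOA of CFT type. We single out a class of scalar products on every $V$-module, which we call tame. Any two of them agree in energy $n$ up to a factor $e^{o(n)}$. We prove that, with respect to tame scalar products, every conformal block of any genus is a trace class operator, for any division of the boundary into incoming and outgoing circles, cf.\ Theorem \ref{theo:main}. Invariant scalar products are tame whenever they exist. Rationality is not needed, so that the theorem also applies to logarithmic theories.

As a consequence, every strongly rational VOA defines a weakly conformal field theory on Hilbert spaces, cf.\ Theorem \ref{theo:segal}, and every holomorphic VOA defines a chiral Segal CFT, cf.\ Theorem \ref{theo:holomorphic}. For unitary VOAs the trace class property can also be obtained by sewing a surface to its mirror image and applying \cite{Gui24}, and we do not claim that this observation is new. That argument has no counterpart in general, since the adjoint of a vertex operator need not be a vertex operator. As far as we know, the general result is new already for the non-unitary minimal models.

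Let us describe the method. A module $W$ has natural norms which measure the cost of creating a vector with the modes of finitely many generating fields. Conformal blocks are bounded for these norms, with the optimal exponential rate. We prove this by a quantitative form of the filtration argument which gives the finite dimensionality of spaces of conformal blocks, cf.\ \cite{AN03,DGT24,Gui24}. The real difficulty is that an outgoing boundary circle requires the \emph{dual} of the corresponding norm on the contragredient module $W'$, and this could be much smaller than the norm on $W$. Our main estimate says that the two differ only by a subexponential factor, cf.\ Proposition \ref{prop:identity}. To prove it we write a high power of $L_0$ as an integral of a product of stress-energy tensors. Many of the insertion points must then be close to each other. By the spanning set theorem of Gaberdiel and Neitzke \cite{GN03}, $q$ colliding fields can be replaced by about $\sqrt q$ generators, and this saving outweighs all the losses.

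There are two things that we do not prove. Our boundary parametrizations are real analytic, as in \cite{GKRV21}, rather than smooth. Moreover, we do not decide whether every holomorphic VOA is unitary, see Remark \ref{rem:unitarity}. Our results show that Segal's trace class and sewing axioms hold whatever the answer is.

The plan of the paper is the following. Section \ref{sec:prelim} fixes the notation and recalls conformal blocks. Section \ref{sec:main} contains the main theorem and its proof. In Section \ref{sec:applications} we deduce Segal's axioms for strongly rational VOAs, and in Section \ref{sec:schellekens} we specialize to holomorphic VOAs and to the Schellekens list.

\section{Preliminaries on vertex operator algebras and conformal blocks}\label{sec:prelim}

\begin{genref}
For VOAs and their modules see \cite{Kac01,FHL93}, and for unitarity see \cite{DL14,CKLW18}. For conformal blocks we follow \cite{FBZ04,Gui24}.
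\end{genref}

Throughout, $V=\bigoplus_{n\geq0}V_n$ is a VOA with vacuum $\Omega$ and conformal vector $\nu\neq0$. We assume that it is \textbf{of CFT type}, i.e.\ $V_0=\C\Omega$, and \textbf{$C_2$-cofinite}, i.e.\ the span $C_2(V)$ of the vectors $a_{(-2)}b$ has finite codimension. It is \textbf{strongly rational} if it is moreover rational and self-dual. We write $Y(a,z)=\sum_pa_{(p)}z^{-p-1}$. For $a$ of weight $d_a$ we set $a_m:=a_{(m+d_a-1)}$, and we extend this notation linearly. Recall the commutator formula
\begin{equation}\label{eq:comm}
[a_{(p)},b_{(p')}]=\sum_{j\geq0}\binom pj(a_{(j)}b)_{(p+p'-j)} .
\end{equation}

By a \textbf{$V$-module} we mean a grading-restricted generalized module of finite length. Thus $L_0$ may have Jordan blocks. In each class modulo $\Z$ we measure the generalized eigenvalues of $L_0$ starting from the lowest one. This gives a grading $W=\bigoplus_{n\geq0}W(n)$ by finite dimensional spaces, with $a_mW(n)\subset W(n-m)$. We call $n$ the \textbf{level}. The operator $A$ which equals $L_0-n$ on $W(n)$ is a module endomorphism. Since $\End_V(W)$ is finite dimensional, $A$ satisfies a polynomial equation. The contragredient module is $W'=\bigoplus_nW(n)^*$, with
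\begin{equation}\label{eq:transpose}
\langle v',a_mv\rangle=\langle (a^*)_{-m}v',v\rangle,\qquad a^*:=e^{L_1}(-1)^{L_0}a .
\end{equation}

Normally ordered products will be written as follows. For an operator $X$ on $W$, let
\begin{equation}\label{eq:rho}
\rho(a_{(p)})X:=a_{(p)}X\quad\text{if }p<0,\qquad \rho(a_{(p)})X:=Xa_{(p)}\quad\text{if }p\geq0 ,
\end{equation}
and extend $\rho$ termwise to formal series of modes. Put $\partial^{(j)}:=\partial_z^j/j!$. For a \textbf{monomial} $u=a^1_{(-j_1)}\cdots a^r_{(-j_r)}\Omega$ with $r$ factors and $j_i\geq1$, we have
\begin{equation}\label{eq:normal}
Y(u,z)=\rho\big(\partial^{(j_1-1)}Y(a^1,z)\big)\cdots\rho\big(\partial^{(j_r-1)}Y(a^r,z)\big)1_W ,
\end{equation}
see \cite[Section 4.4]{Kac01}.

We fix $\Delta\geq2$ such that $V=V_{\leq\Delta}+C_2(V)$, and a homogeneous basis $\cS$ of $V_1\oplus\dots\oplus V_\Delta$ containing $\nu$. From now on the factors of monomials are taken from $\cS$. We will use $C_2$-cofiniteness through the following result.

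\begin{prop}\label{prop:GN}
The space $V_h$ is spanned by monomials with at most $\sqrt{2h}$ factors. The weights of the factors of each such monomial have sum at most $h$.
\end{prop}

\begin{proof}
By \cite[Proposition 8]{GN03}, $V$ is spanned by the monomials with $j_1>\dots>j_r\geq1$. The weight of such a monomial is $\sum_i(d_{a^i}+j_i-1)$. This is at least $\sum_id_{a^i}$, and also at least $\sum_ij_i\geq r(r+1)/2$.
\end{proof}

\begin{defin}
A \textbf{parametrized surface} $\fX$ is a compact Riemann surface, possibly disconnected, with distinct points $x_1,\dots,x_k$ and local coordinates $\eta_i$ centered at $x_i$. We require that every component contains one of the points, and that the $\eta_i$ map pairwise disjoint open sets biholomorphically onto a disc $\{|z|<r'\}$ with $r'>1$.

A \textbf{holomorphic family} $(\fX_t)_{t\in\cB}$ is a proper holomorphic submersion $\pi:\cC\to\cB$ with one dimensional fibers, with sections $x_i$ and holomorphic functions $\eta_i$ which make each fiber a parametrized surface. Locally on $\cB$, the maps $(\pi,\eta_i)$ are required to identify disjoint neighborhoods of the sections with $\cB\times\{|z|<r'\}$.
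\end{defin}

Removing the discs $\{|\eta_i|<1\}$ leaves a compact Riemann surface with analytically parametrized boundary. Every such surface without closed components is obtained in this way.

On a Riemann surface there are vector bundles $\cV_{\leq d}$ with fiber $V_{\leq d}$, which are trivialized by any local coordinate \cite{FBZ04}. Let $\omega$ be the canonical bundle and $W_1,\dots,W_k$ be $V$-modules. A meromorphic section $\sigma$ of $\cV_{\leq d}\otimes\omega$ on $\fX$, with poles only at the $x_i$, has an expansion in the coordinate $\eta_i$. It acts on $W_i$ by letting the term $b\,\eta_i^{p}d\eta_i$ act as $b_{(p)}$.

\begin{defin}
A \textbf{conformal block} on $\fX$ is a linear functional $\xi$ on $W_1\otimes\dots\otimes W_k$ such that
\begin{equation}\label{eq:ward}
\sum_{i=1}^k\xi(v_1\otimes\dots\otimes\sigma v_i\otimes\dots\otimes v_k)=0
\end{equation}
for all $d$, all $\sigma$ as above and all $v_i\in W_i$. Blocks $\xi_t$ on $\fX_t$ form a \textbf{holomorphic family} if $t\mapsto\xi_t(v)$ is holomorphic for every $v$.
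\end{defin}

We denote by $\xi_{n_1\dots n_k}\in W_1(n_1)^*\otimes\dots\otimes W_k(n_k)^*$ the components of $\xi$. The symbol $\|\cdot\|_\pi$ stands for the projective tensor norm. The symbol $e^{o(n)}$ stands for a quantity which, for every $\varepsilon>0$, is bounded by a constant times $e^{\varepsilon n}$. The letter $C$ denotes constants, which may change from line to line.

\section{From $C_2$-cofiniteness to Hilbert spaces}\label{sec:main}

In this section we prove our main result. Tame scalar products are introduced in Definition \ref{def:tame}. They always make the spaces $W(n)$ mutually orthogonal.

\begin{theo}\label{theo:main}
Let $V$ be a $C_2$-cofinite VOA of CFT type.
\begin{itemize}
\item[(i)] Every $V$-module $W$ has a tame scalar product. The norms of any two tame scalar products agree on $W(n)$ up to a factor $e^{o(n)}$. The dual of a tame scalar product on $W$ is tame on $W'$.
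\item[(ii)] If $V$ and $W$ are unitary, then the invariant scalar product of $W$ is tame.
\item[(iii)] Let $W_1,\dots,W_k$ be $V$-modules with tame scalar products. Then every conformal block $\xi$ on a parametrized surface satisfies
\[
\sum_{n_1,\dots,n_k\geq0}\|\xi_{n_1\dots n_k}\|_\pi<\infty .
\]
For a holomorphic family of blocks the convergence is locally uniform.
\end{itemize}
\end{theo}

\subsection{Word norms}

Let $W$ be a $V$-module. Choose $n_0$ such that $W(0)\oplus\dots\oplus W(n_0)$ generates $W$, and a homogeneous basis $\cG$ of this subspace.

A \textbf{letter} is a mode $a_m$ with $a\in\cS$, and $m$ is its \textbf{index}. A \textbf{word} is a formal product $x=a^1_{m_1}\cdots a^r_{m_r}$ of letters. Its \textbf{weight} is $|x|:=\sum_id_{a^i}$. It is a \textbf{creation word} if all its indices are negative.

When $x$ is applied to a vector of level $n$, it passes through the levels $n$, $n-m_r$, $n-m_r-m_{r-1}$, and so on. If one of these is negative, the result is zero and we discard the word. For $g\in\cG$, the \textbf{size} of $(x,g)$ is the highest level passed through, plus $2\Delta|x|$. The size bounds the number of letters and the absolute values of their indices. Note that $|x|\leq\Delta n$ if $x$ is a creation word and $xg$ has level $n$.

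\begin{lem}\label{lem:expand}
Let $u$ be a monomial with $r$ factors, whose weights have sum $p$. There is a constant $C$ with the following property. If $s\geq2$ and $0\leq n,n-m\leq s$, then the restriction of $u_m$ to $W(n)$ is a linear combination of words with $r$ letters and weight $p$. The absolute values of the coefficients have sum at most $Cs^C$, and the words pass through levels at most $\max(n,n-m)+p$.
\end{lem}

\begin{proof}
By \eqref{eq:normal}, $u_m$ is the sum over $m_1+\dots+m_r=m$ of the operators $\rho(a^1_{m_1})\cdots\rho(a^r_{m_r})1_W$, with coefficients which are polynomials in the $m_i$. The letters placed on the right by $\rho$ have $m_i>-d_{a^i}$, so together they raise the level by at most $p$. Those placed on the left have negative index. This gives the bound on the levels, and hence $|m_i|\leq s+p$ in all the terms which are not discarded.
\end{proof}

Let $\lambda,\Gamma\geq1$ and let $\gamma:\Z\to[1,\Gamma]$ be a function. The \textbf{cost} of a word is $\varpi(x):=\lambda^{|x|}\prod_i\gamma(m_i)$. For $v\in W(n)$ we set
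\[
\|v\|_{\lambda,\gamma}:=\inf\Big\{\sum_j|c_j|\varpi(x_j)\ :\ v=\sum_jc_jx_jg_j\Big\},
\]
where the $x_j$ are creation words and $g_j\in\cG$. We write $\|v\|_\lambda$ when $\gamma=1$. The function $\gamma$ will only be needed in Subsection \ref{subsec:blocks}.

\begin{lem}\label{lem:words}
There is a constant $C_0$, depending only on $V$, $W$, $\cS$ and $\cG$, with the following property. Let $s\geq2$, assume that $\vartheta:=C_0\Gamma^{2\Delta}s^{C_0}/\lambda\leq1$, and let $(x,g)$ have size at most $s$. Then:
\begin{itemize}
\item[(a)] $\|xg\|_{\lambda,\gamma}\leq\varpi(x)$;
\item[(b)] $\|xg\|_{\lambda,\gamma}\leq\vartheta\varpi(x)$ if $x$ is not a creation word;
\item[(c)] $\|xg-\tilde xg\|_{\lambda,\gamma}\leq\vartheta\varpi(x)$ if $x$ is a creation word and $\tilde x$ is a reordering of it.
\end{itemize}
\end{lem}

\begin{proof}
We use induction on $|x|$, the case of the empty word being trivial. Suppose that two adjacent letters of $x$ are replaced by their commutator. By \eqref{eq:comm}, Proposition \ref{prop:GN} and Lemma \ref{lem:expand}, we obtain a linear combination of vectors $yg$ with $|y|<|x|$, whose coefficients have absolute sum at most $Cs^C$. In each $y$ the two letters have been replaced by fewer than $2\Delta$ letters, so $\varpi(y)\leq\Gamma^{2\Delta}\varpi(x)/\lambda$. The highest level has grown by at most $2\Delta$, so $(y,g)$ has size at most $s$. By the inductive hypothesis (a), the linear combination has norm at most $C\Gamma^{2\Delta}s^C\varpi(x)/\lambda$.

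A creation word can be reordered with at most $s^2$ adjacent transpositions, which do not change the size. This proves (c), if $C_0$ is large enough.

For (b), move the rightmost letter of non-negative index to the right end of the word. This takes at most $s$ transpositions, which do not increase the size. The letter then maps $g$ to a linear combination of elements of $\cG$ with bounded coefficients, and the remaining word has cost at most $\varpi(x)/\lambda$. So (b) follows from the inductive hypothesis.

Finally, (a) holds by definition for creation words, and by (b) for all other words.
\end{proof}

By Proposition \ref{prop:GN} and Lemma \ref{lem:expand}, the vectors $xg$ span $W$. The proof above shows that it is enough to use creation words, with their letters in any prescribed order. Therefore $\|\cdot\|_{\lambda,\gamma}$ is a norm on each $W(n)$. Moreover, counting partitions with $|\cS|$ colors gives
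\begin{equation}\label{eq:dim}
\dim W(n)=e^{o(n)} .
\end{equation}
The norms $\|\cdot\|_\lambda$ increase with $\lambda$, and
\begin{equation}\label{eq:compare}
\|v\|_{1}\leq\|v\|_\lambda\leq\lambda^{\Delta n}\|v\|_1\quad(v\in W(n)),\qquad \|\cdot\|_{\lambda,\gamma}\leq\|\cdot\|_{\lambda\Gamma}.
\end{equation}
We define word norms on $W'$ in the same way, after a choice of generators.

\begin{cor}\label{cor:energy}
There are constants $\kappa_0$ and $C$ such that the following holds whenever $\lambda\geq(H+2)^{\kappa_0}$ and $0\leq n,n-m\leq H$. For $a\in\cS$, $v\in W(n)$ and $v'\in W'(n)$,
\[
\|a_mv\|_\lambda\leq\lambda^{d_a}\|v\|_\lambda,\qquad
\|(a^*)_mv'\|_\lambda\leq C\lambda^{d_a}\|v'\|_\lambda,\qquad
|\langle v',v\rangle|\leq C\|v\|_\lambda\|v'\|_\lambda .
\]
\end{cor}

\begin{proof}
If $x$ is a creation word and $xg$ has level $n$, then $(a_mx,g)$ has size at most $C(H+2)$. So Lemma \ref{lem:words}(a) gives the first inequality for all $\lambda\geq\lambda'$, where $\lambda'$ is a fixed power of $H+2$. Applied to $W'$ it gives the second one, because $a^*\in V_{\leq d_a}$.

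For the third one, use \eqref{eq:transpose} to move the letters of $x$ onto $v'$. We end up in level at most $n_0$, where the pairing is bounded for $\|\cdot\|_1$. Hence
$|\langle v',xg\rangle|\leq C(C\lambda')^{|x|}\|v'\|_{\lambda'}$.
This gives the claim for $\lambda\geq C\lambda'$.
\end{proof}

\subsection{The norm of the identity}

We identify $\End W(n)$ with $W(n)\otimes W'(n)$. In this subsection $\|\cdot\|_\pi$ is the projective tensor norm obtained from the norms $\|\cdot\|_\lambda$ on the two factors. We set
\[
\tau_\lambda(n):=\|1_{W(n)}\|_\pi .
\]
This number measures how far the two word norms are from being dual to each other.

\begin{prop}\label{prop:identity}
Let $\kappa>0$ and $\lambda_N:=(N+2)^\kappa$. Then $\max_{n\leq N}\tau_{\lambda_N}(n)=e^{o(N)}$.
\end{prop}

\begin{proof}
Since $\tau_\lambda$ increases with $\lambda$, we may take $\kappa\geq1$ so large that Corollary \ref{cor:energy} applies to $\lambda=\lambda_N$ and $H=(\Delta+1)N$. Fix $\delta\in(0,1]$. Let $N$ be large, let $\sqrt N\leq n\leq N$, and write $\tau:=\tau_{\lambda}$. Constants may depend on $\kappa$ and $\delta$, but not on $N$ and $n$. We set
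\[
M:=\max_{0\leq m\leq n}e^{2\delta m}\tau(n-m),\qquad \varepsilon:=\frac1{8(\Delta+2)},\qquad w:=\lceil N^\varepsilon\rceil .
\]
Our aim is to show that
\begin{equation}\label{eq:aim}
\tau(n)\leq M/2
\end{equation}
for all sufficiently large $N$. We may assume that $M>0$. In this proof letters are written in the form $a_{(p)}$.

\smallskip
\textit{First step: an a priori estimate.}
For letters $\alpha_i=a^i_{(p_i)}$, let $F(\alpha_1\cdots\alpha_r)\in\End W(n)$ be the compression to $W(n)$ of $\rho(\alpha_1)\cdots\rho(\alpha_r)1_W$. The latter operator has the form $x_Lx_R$, where $x_L$ is a creation word raising the level by some $m\geq0$. The compression vanishes unless $m\leq n$ and $x_R$ lowers the level by $m$. In this case
\[
\sum_i|p_i|\leq2m+\Delta r .
\]
In particular, for each $r$ only finitely many words give a non-zero result. So $F$ extends multilinearly to formal series $\alpha=\sum_{a,p}\alpha_{a,p}a_{(p)}$ of letters. For $0\leq k\leq w$ we put
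\[
|\alpha|_k:=\sum_{a,p}|\alpha_{a,p}|e^{-\delta_k|p|},\qquad \delta_k:=\delta\Big(1-\frac{k}{2w}\Big)\in[\delta/2,\delta] .
\]
Note that $|\alpha|_k$ increases with $k$.

Let $r\leq w$. Insert a decomposition of $1_{W(n-m)}$ into elementary tensors between $x_L$ and $x_R$, and transpose $x_R$ by means of \eqref{eq:transpose}. All the levels involved are at most $(\Delta+1)N$. So Corollary \ref{cor:energy} bounds the norm of the compression of $x_Lx_R$ by $(C\lambda^\Delta)^r\tau(n-m)$. Since $\tau(n-m)\leq Me^{-2\delta m}$, we get for large $N$
\begin{equation}\label{eq:apriori}
\|F(\alpha_1\cdots\alpha_r)\|_\pi\leq M\prod_{i=1}^r\mu|\alpha_i|_0,\qquad \mu:=N^{\kappa'},\quad\kappa':=\Delta\kappa+1 .
\end{equation}

Let $T(z):=\sum_p\nu_{(p)}z^{-p-1}$. A \emph{string with $k$ free points} is a product $y$ of at most $w$ series, of which $k$ are marked and have the form $T(z)$ with $|z|=1$. The other factors $\alpha_j$ are arbitrary series with $|\alpha_j|_k<\infty$. Let $S_k$ be the least constant such that
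\[
\|F(y)\|_\pi\leq S_kM\prod_j\mu|\alpha_j|_k
\]
for all such strings, where the product runs over the unmarked factors. By \eqref{eq:apriori}, $S_k\leq(C\mu)^k$. We are going to improve this bound when $k$ is large.

\smallskip
\textit{Second step: moving a free point.}
Left and right multiplications commute. Thus $[\rho(\nu_{(p)}),\rho(b_{(p')})]=0$ if exactly one of $p,p'$ is negative. Otherwise this commutator equals $\pm\rho([\nu_{(p)},b_{(p')}])$. To see this, note that $\nu_{(j)}b\in V_{\leq\Delta}$ for $j\geq1$, and that $(\nu_{(0)}b)_{(l)}=-l\,b_{(l-1)}$. Hence, by \eqref{eq:comm}, $[\nu_{(p)},b_{(p')}]$ is a linear combination of letters $b'_{(l)}$, where $l$ is negative if $p,p'<0$ and non-negative if $p,p'\geq0$. The vacuum does not contribute. Moreover $|l|\geq|p|+|p'|-\Delta-1$, and the coefficients are bounded by $C(1+|p|+|p'|)^{\Delta+1}$.

Consequently, transposing a marked factor $T(z)$ and an adjacent factor $\alpha$ changes $F(y)$ by $F(\tilde y)$, where in $\tilde y$ the two factors are replaced by a single series $\beta$.

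If $\alpha$ is unmarked, we sum over $p$ and use $\delta_{k-1}-\delta_k=\delta/2w$ to get
\[
|\beta|_{k-1}\leq C\sum_{b,p'}|\alpha_{b,p'}|(1+|p'|)^{\Delta+1}e^{-\delta_{k-1}|p'|}\leq Cw^{\Delta+1}|\alpha|_k .
\]

If $\alpha=T(z')$ is marked, then $\beta=\sum_pc_p\nu_{(p)}$ with $|c_p|\leq C(1+|p|)^2$. Each $\nu_{(p)}$ is the average of $z^{p+1}T(z)$ over the unit circle. So the part of $\beta$ with $|p|\leq w$ is a superposition of marked factors, of total mass at most $Cw^3$. The remaining part $\beta'$ satisfies $\mu|\beta'|_{k-2}\leq C\mu e^{-\delta w/4}\leq1$ for large $N$, and we regard it as an unmarked factor.

In both cases, for $k\geq2$, the transposition changes $F(y)$ by a term of norm at most
\begin{equation}\label{eq:swap}
Cw^{\Delta+1}(S_{k-1}+S_{k-2})\,M\prod_j\mu|\alpha_j|_k .
\end{equation}

\smallskip
\textit{Third step: colliding points.}
Fix an integer $q\geq2$ so large that, with $K:=\lceil2\kappa'q/\varepsilon\rceil$,
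\begin{equation}\label{eq:q}
\kappa'\sqrt{4q+2K}\leq q/8 .
\end{equation}
This is possible because $K=O(q)$. Both $q$ and $K$ are independent of $N$. Put $R:=\lceil N^{\varepsilon/2}\rceil$, and consider a string with $k$ free points, where $qR\leq k\leq w$.

Divide the unit circle into $R$ equal arcs. One of them contains $q$ of the free points. Call them $z_0+u_1,\dots,z_0+u_q$, with $|z_0|=1$ and $|u_i|\leq2\pi/R$. We move the corresponding factors to the right end of the string. This takes at most $qw$ transpositions, each with an error bounded by \eqref{eq:swap}. It remains to estimate $\Phi(1)$, where
\[
\Phi(\zeta):=F\big(y_0\,T(z_0+\zeta u_1)\cdots T(z_0+\zeta u_q)\big)
\]
and $y_0$ has $k-q$ free points. Write $P:=M\prod_j\mu|\alpha_j|_k$.

The function $\Phi$ is holomorphic near the disc $|\zeta|\leq\zeta_0:=\delta R/16\pi$. On this disc $|\zeta u_i|\leq\delta/8$, and so $|T(z_0+\zeta u_i)|_{k-q}\leq C$. Regarding these $q$ factors as unmarked, we get $\|\Phi(\zeta)\|_\pi\leq C\mu^qS_{k-q}P$. By Cauchy's estimates, the terms of order at least $K$ in the Taylor series of $\Phi$ contribute to $\Phi(1)$ at most
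\[
C\zeta_0^{-K}\mu^qS_{k-q}P\leq CS_{k-q}P ,
\]
by the choice of $K$.

The terms of order less than $K$ form a linear combination, with boundedly many bounded coefficients, of operators
\[
F\big(y_0\,\partial^{(j_1)}T(z_0)\cdots\partial^{(j_q)}T(z_0)\big),\qquad j_1+\dots+j_q<K .
\]
By \eqref{eq:normal}, applying the last $q$ factors to $1_W$ through $\rho$ gives the field of the vector $u=\nu_{(-j_1-1)}\cdots\nu_{(-j_q-1)}\Omega$. Thus the operator depends only on $u$, and it does so linearly. The weight of $u$ is less than $2q+K$. By Proposition \ref{prop:GN}, $u$ is a fixed linear combination of monomials with at most $\sqrt{4q+2K}\leq q$ factors.

Using \eqref{eq:normal} again, we can therefore replace the last $q$ factors by at most $\sqrt{4q+2K}$ unmarked factors. These have the form $\partial^{(j)}Y(a,z_0)$, with $a\in\cS$ and $j$ bounded, so their norms $|\cdot|_{k-q}$ are bounded. By \eqref{eq:q}, these terms contribute at most $CN^{q/8}S_{k-q}P$.

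Since $w^{\Delta+2}\leq CN^{1/8}$, we have proved that
\[
S_k\leq CN^{1/8}(S_{k-1}+S_{k-2})+CN^{q/8}S_{k-q}\qquad(qR\leq k\leq w).
\]
For $k<qR$ we use $S_k\leq D:=(C\mu)^{qR}$. For large $N$, induction on $k$ now gives
\begin{equation}\label{eq:Sk}
S_k\leq DN^{k/4}\qquad(0\leq k\leq w).
\end{equation}
Note that $\log D=O(N^{\varepsilon/2}\log N)=o(w)$.

\smallskip
\textit{Fourth step: conclusion.}
The restriction of $L_0^w$ to $W(n)$ is $F(\nu_{(1)}\cdots\nu_{(1)})$. This is an average, with unimodular coefficients, of the values of $F$ on strings with $w$ free points. So its projective norm is at most $MDN^{w/4}$.

On $W(n)$ we have $L_0=n+A$, where $A$ satisfies a fixed polynomial equation and has operator norm at most $2\lambda^2$. For large $N$, the function $z\mapsto(n+z)^{-w}$ is bounded by $(2/n)^w$ on a fixed disc containing the roots of this polynomial. Hence $L_0^{-w}$ is a polynomial in $A$ of bounded degree, with coefficients bounded by $C(2/n)^w$. Since $n\geq\sqrt N$, we obtain
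\[
\tau(n)\leq C\lambda^C(2/n)^wMDN^{w/4}\leq C\lambda^CD\,(2N^{-1/4})^wM .
\]
This proves \eqref{eq:aim} for large $N$.

By \eqref{eq:aim}, the maximum of $e^{-2\delta j}\tau(j)$ over $0\leq j\leq N$ is attained at some $j<\sqrt N$. Set $\tau^*(N):=\max_{n\leq N}\tau_{\lambda_N}(n)$. Using \eqref{eq:compare} to change $\lambda$ in the levels below $\sqrt N$, we find
\[
\tau^*(N)\leq e^{2\delta N}\lambda_N^{2\Delta\sqrt N}\tau^*(\lfloor\sqrt N\rfloor)\leq e^{3\delta N}\tau^*(\lfloor\sqrt N\rfloor)
\]
for all large $N$. Iteration gives $\limsup_NN^{-1}\log\tau^*(N)\leq3\delta$. As $\delta$ is arbitrary, the proof is complete.
\end{proof}

\subsection{Estimates for conformal blocks}\label{subsec:blocks}

We now bound conformal blocks in the word norms. It is essential that the radius $r$ below can be any number smaller than $r'$.

\begin{prop}\label{prop:blocks}
Let $(\fX_t)_{t\in\cB}$ be a holomorphic family, with coordinate discs of radius $r'$. Let $0<r<r'$, and let $W_1,\dots,W_k$ be $V$-modules. Every point of $\cB$ has a neighborhood for which there are constants $C$, $\kappa$ and $n_*$ with the following property. If $t$ is in this neighborhood, $\xi$ is a conformal block on $\fX_t$, $v_i\in W_i(n_i)$ and $N=n_1+\dots+n_k$, then
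\[
|\xi(v_1\otimes\dots\otimes v_k)|\leq C\|\xi\|_{\mathrm{low}}\,r^{-N}\prod_{i=1}^k\|v_i\|_{(N+2)^\kappa}.
\]
Here $\|\xi\|_{\mathrm{low}}$ is a fixed norm of the restriction of $\xi$ to the finite dimensional subspace of total level less than $n_*$.
\end{prop}

\begin{proof}
\textit{First step: Ward identities.}
Let $Z\subset\cC$ be the divisor of the marked sections, and let $\omega$ be the relative canonical bundle. By Serre vanishing there is $m_1\geq0$ such that, for all $d\leq\Delta$, the bundle $\mathcal F=\cV_{\leq d}\otimes\omega(m_1Z)$ has no first cohomology on the given fiber. Shrink $\cB$ to a small polydisc. Then $R^1\pi_*\mathcal F=0$ by semicontinuity, and so $H^1(\cC,\mathcal F)=0$ by Cartan's Theorem B.

Cover $\cC$ by $U_0:=\cC\setminus\bigcup_l\{|\eta_l|\leq r\}$ and $U_1:=\bigcup_l\{|\eta_l|<r'\}$. By the Mayer--Vietoris sequence, the map
\[
H^0(U_0,\mathcal F)\oplus H^0(U_1,\mathcal F)\to H^0(U_0\cap U_1,\mathcal F),\qquad(f_0,f_1)\mapsto f_0+f_1,
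\]
is surjective. It is therefore an open map of Fr\'echet spaces.

Put $m_0:=m_1+\Delta$. Let $a\in\cS$, $d=d_a$ and $m\geq m_0$. Let $f$ be equal to $a\,\eta_i^{d-1-m}d\eta_i$ near the $i$-th section and to zero near the other ones. On $U_0\cap U_1$ it is bounded by $Cr^{-m}$. By openness we can write $f=f_0+f_1$, where $f_1$ is bounded by $Cr^{-m}$ on the circles $|\eta_l|=r$, for $t$ in a fixed compact neighborhood of the given point.

The sections $f_0$ and $f-f_1$ glue to a meromorphic section with poles only on $Z$. We insert it in \eqref{eq:ward} and apply Cauchy's estimates to $f_1$. Writing $b^{(l)}_j$ for the action of $b_j$ on the $l$-th factor, we obtain
\begin{equation}\label{eq:wardbound}
\xi(a^{(i)}_{-m}v)=\sum_{l=1}^k\sum_{b}\sum_{j>-m_0}c^l_{b,j}\,\xi(b^{(l)}_jv),\qquad|c^l_{b,j}|\leq C_1r^{-m-j} .
\end{equation}
Here $b$ runs over the elements of $\cS\cup\{\Omega\}$ of weight at most $d$, and $C_1$ is independent of $m$, $j$ and $t$.

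Call a creation letter $a_{-m}$ \emph{high} if $m\geq m_0$, and \emph{low} otherwise. Let $\Lambda\geq1$ and $\kappa$ be constants, to be chosen in this order. We use the norms $\|\cdot\|:=\|\cdot\|_{\lambda,\gamma}$ given by
\[
\lambda:=(N+2)^\kappa,\qquad\gamma(-m):=\Lambda^{\min(m,m_0)}\ \ (m>0),\qquad\gamma(-m):=1\ \ (m\leq0).
\]
All the words below have size at most $C(N+2)$, so Lemma \ref{lem:words} applies when $\kappa$ is large. Given a creation word $x$, we call a vector \emph{negligible} if its norm is at most $C(N+2)^C\varpi(x)/\lambda$. Here $C$ may depend on $\Lambda$, but not on $N$, $\kappa$ or $x$.

\smallskip
\textit{Second step: repeated low letters.}
We claim that there are $\ell_1$ and $C_2\geq1$, independent of $\Lambda$, with the following property. If a low letter occurs at least $\ell_1$ times in a creation word $x$, and $xg$ has level at most $N$, then
\begin{equation}\label{eq:low}
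xg=\sum_\alpha c_\alpha x_\alpha g+\text{a negligible vector},\qquad\sum_\alpha|c_\alpha|\leq C_2 .
\end{equation}
Here each $x_\alpha$ is a creation word which contains a high letter, raises the level by the same amount as $x$, and satisfies $\varpi(x_\alpha)\leq\varpi(x)$.

Fix $\ell_0>2\Delta^2$. For commuting variables $y_1,y_2,\dots$, let $P_h$ be the coefficient of $z^h$ in $(\sum_{m\geq1}y_mz^m)^{\ell_0}$. Consider the ideal generated by all the $P_h$ and by the $y_m$ with $m\geq m_0$. Modulo this ideal the polynomial $\sum_{m<m_0}y_mz^m$ is nilpotent, and hence so are its coefficients. Thus there is $\ell_1$ such that, for each $m<m_0$,
\begin{equation}\label{eq:nilpotent}
y_m^{\ell_1}=\sum_\alpha c_\alpha M_\alpha+\sum_\beta c'_\beta Q_\beta P_{h_\beta}.
\end{equation}
Here $M_\alpha$ and $Q_\beta$ are products of variables, and each $M_\alpha$ contains a variable of index at least $m_0$. By homogeneity we may assume that every product on the right has $\ell_1$ factors, whose indices add up to $\ell_1m$.

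By Lemma \ref{lem:words}(c), reordering a creation word of cost at most $\varpi(x)$ produces a negligible error. So we may assume that $x=(a_{-m})^{\ell_1}x'$, and substitute $y_j=a_{-j}$ in \eqref{eq:nilpotent}. All the resulting words have cost at most $\varpi(x)$, because $\min(j,m_0)\leq j$ for all $j$, with equality for $j=m$. It remains to see that $Q_\beta P_{h}x'g$ is negligible, where $h=h_\beta$.

Let $u:=(a_{(-1)})^{\ell_0}\Omega$. By \eqref{eq:normal}, $u_{-h}$ is the sum of the normally ordered products $a_{m_1}\cdots a_{m_{\ell_0}}$ with $\sum_im_i=-h$. The creation words among them give $P_h$, up to reordering. The others are at most $C(N+2)^C$ in number, and their contribution is negligible by Lemma \ref{lem:words}(b). On the other hand, by Proposition \ref{prop:GN}, $u$ is a linear combination of monomials whose factors have total weight at most $\Delta\sqrt{2\ell_0d_a}<\ell_0d_a$. So $Q_\beta u_{-h}x'g$ is negligible by Lemma \ref{lem:expand} and Lemma \ref{lem:words}(a). This proves \eqref{eq:low}.

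\smallskip
\textit{Third step: a maximum argument.}
Let $M$ be the maximum of the ratio
\[
r^n|\xi(x_1g_1\otimes\dots\otimes x_kg_k)|\Big/\prod_i\varpi(x_i)
\]
over all tuples of creation words and generators of total level $n\leq N$. Then
\begin{equation}\label{eq:M}
|\xi(v_1\otimes\dots\otimes v_k)|\leq Mr^{-n}\prod_i\|v_i\|
\end{equation}
for homogeneous vectors of total level $n\leq N$.

Consider a tuple in which some $x_i$ contains a high letter $a_{-m}$. Move this letter to the left end of $x_i$, with a negligible error, and apply \eqref{eq:wardbound}. The term with index $j$ has total level $n-m-j\leq n$. So \eqref{eq:M} applies to it, and the powers of $r$ combine to $r^{-n}$.

There are boundedly many terms with $j<0$. In each of them a high letter has been replaced by a low letter of no larger weight, so the total cost has been divided by at least $\Lambda$. There are at most $C(N+2)$ non-zero terms with $j\geq0$. Each of them gains a factor $C(N+2)^C/\lambda$, by Lemma \ref{lem:words}(b) or because $b=\Omega$. Hence the ratio for our tuple is at most
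\[
\big(C_3/\Lambda+C(N+2)^C/\lambda\big)M ,
\]
where $C_3$ is independent of $\Lambda$.

Now choose $n_*$ so large that every tuple of total level at least $n_*$ contains either a high letter, or a word in which some low letter occurs $\ell_1$ times. This is possible because there are finitely many low letters. By \eqref{eq:low} and the previous estimate, the ratio for any such tuple is at most
\[
\big(C_2C_3/\Lambda+C(N+2)^C/\lambda\big)M .
\]
We choose first $\Lambda$ and then $\kappa$ so that this is at most $M/2$ for all $N\geq0$. Then $M$ is attained in total level less than $n_*$, and so $M\leq C\|\xi\|_{\mathrm{low}}$. The proposition follows from \eqref{eq:M} and the last inequality in \eqref{eq:compare}, after increasing $\kappa$.
\end{proof}

\subsection{Tame scalar products}

\begin{defin}\label{def:tame}
Let $|\cdot|$ be a family of norms on the spaces $W(n)$, and let $|\cdot|^*$ be the dual norms on the spaces $W'(n)$. The family is \textbf{tame} if there is $\kappa$ such that
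\[
|v|\leq e^{o(n)}\|v\|_{(n+2)^\kappa},\qquad|v'|^*\leq e^{o(n)}\|v'\|_{(n+2)^\kappa}
\]
for all $v\in W(n)$ and $v'\in W'(n)$. A scalar product on $W$ is tame if the spaces $W(n)$ are mutually orthogonal and its norms are tame.
\end{defin}

If the two inequalities hold for one $\kappa$, they hold for all larger ones. The definition does not depend on $\Delta$, on $\cS$ or on the generators of $W$ and $W'$. Indeed, by Lemma \ref{lem:expand} and Corollary \ref{cor:energy}, the letters of any other choice act with polynomially bounded norms. So the word norms of one choice are bounded by those of the other, up to a polynomial factor and an increase of $\kappa$.

\begin{proof}[Proof of Theorem \ref{theo:main}]
Let $\kappa\geq\kappa_0$. The norms $\|\cdot\|_{(n+2)^\kappa}$ on the spaces $W(n)$ are tame, by the third inequality of Corollary \ref{cor:energy}. By John's theorem, a norm on $W(n)$ agrees with a Hilbert norm up to a factor $C\sqrt{\dim W(n)}$. By \eqref{eq:dim} we obtain a tame scalar product. The assertion on duals holds by definition.

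Let $|\cdot|$ be tame, let $\kappa$ be large, let $n\leq N$ and put $\lambda=(N+2)^\kappa$. If $1_{W(n)}=\sum_iv_i\otimes v_i'$, then $v=\sum_i\langle v_i',v\rangle v_i$ for $v\in W(n)$. Hence
\[
\|v\|_\lambda\leq|v|\sum_i|v_i'|^*\|v_i\|_\lambda\leq e^{o(N)}|v|\sum_i\|v_i'\|_\lambda\|v_i\|_\lambda .
\]
Taking the infimum and using Proposition \ref{prop:identity}, we get
\begin{equation}\label{eq:reverse}
\|v\|_{(N+2)^\kappa}\leq e^{o(N)}|v|\qquad(v\in W(n),\ n\leq N).
\end{equation}
Together with Definition \ref{def:tame}, this shows that any two tame norms agree up to a factor $e^{o(n)}$. So (i) is proved.

For (ii), let $\theta$ be the PCT operator of $V$ and $(\cdot|\cdot)$ be the invariant scalar product of $W$. The adjoint of $a_m$ is $(\theta a^*)_{-m}$, and $\theta a^*\in V_{\leq d_a}$. Let $x$ be a creation word such that $xg$ has level $n$, and let $x^\dagger$ be its adjoint. By Corollary \ref{cor:energy} with $\lambda=(n+2)^{\kappa_0}$,
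\[
(xg|xg)=(g|x^\dagger xg)\leq C\|x^\dagger xg\|_\lambda\leq C(C\lambda)^{2|x|},
\]
where we used that $x^\dagger xg$ has level at most $n_0$. This gives the first inequality of Definition \ref{def:tame}. The second one follows in the same way, because the dual scalar product on $W'$ is invariant.

For (iii), choose $1<r<r'$ and put $N=\sum_in_i$. By Proposition \ref{prop:blocks} and \eqref{eq:reverse}, the values of $\xi_{n_1\dots n_k}$ on tensor products of unit vectors are bounded by $\|\xi\|_{\mathrm{low}}\,r^{-N}e^{o(N)}$. Expanding in orthonormal bases and using \eqref{eq:dim}, we find
\[
\|\xi_{n_1\dots n_k}\|_\pi\leq\|\xi\|_{\mathrm{low}}\,r^{-N}e^{o(N)} .
\]
This is summable. The bound is locally uniform in $t$, and $\|\xi_t\|_{\mathrm{low}}$ is locally bounded for a holomorphic family of blocks.
\end{proof}

\begin{rem}
Suppose that a family of norms satisfies polynomial energy bounds, i.e.\ $|a_mv|\leq C(n+|m|+1)^C|v|$ for $a\in\cS$ and $v\in W(n)$. By \eqref{eq:transpose} the dual norms satisfy bounds of the same kind, and so the family is tame. Thus two such families on a module over a $C_2$-cofinite VOA always agree up to a subexponential factor.
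\end{rem}

\section{General applications to chiral CFT}\label{sec:applications}

We now translate Theorem \ref{theo:main} into the language of \cite[Sections 4 and 5]{Seg04}. Let $V$ be strongly rational. Choose a representative $W$ for each of the finitely many classes of irreducible $V$-modules. Fix a tame scalar product on $W$, and let $\cH_W$ be the completion. We give $W'$ the dual scalar product, so that its completion is the dual of $\cH_W$.

A \textbf{labelled cobordism} $\Sigma$ is a compact Riemann surface with analytically parametrized boundary, in which each boundary circle is incoming or outgoing and is labelled by one of the modules $W$. We glue a disc to each circle. If $z$ is the boundary parameter, the local coordinate is $z$ at an incoming circle and $1/z$ at an outgoing one. At the center of the disc we place $W$ in the first case and $W'$ in the second.

Let $E(\Sigma)$ be the resulting space of conformal blocks. On a closed component we add a point labelled by $V$, and the corresponding argument of a block is always taken to be $\Omega$. By the propagation of vacua \cite{FBZ04}, adding such points changes neither $E(\Sigma)$ nor the values of the blocks. We write $\cH_{\mathrm{in}}$ and $\cH_{\mathrm{out}}$ for the Hilbert space tensor products of the spaces $\cH_W$ over the incoming and the outgoing circles.

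We recall the results which make $E$ a modular functor, see \cite{DGT24} and \cite[Sections 11--13]{Gui24}.

\begin{prop}\label{prop:modular}
The spaces $E(\Sigma)$ are finite dimensional, form holomorphic vector bundles in families, and take disjoint unions to tensor products. Let $\check\Sigma$ be obtained by sewing an outgoing circle of a cobordism to an incoming one, and let $\Sigma_W$ be this cobordism with both circles labelled by $W$. For $\xi\in E(\Sigma_W)$, the series
\begin{equation}\label{eq:sewing}
\check\xi(v):=\sum_{n\geq0}\sum_\alpha\xi(v\otimes e_{n,\alpha}\otimes e_n^\alpha),
\end{equation}
where $e_{n,\alpha}$ and $e_n^\alpha$ are dual bases of $W(n)$ and $W'(n)$, converges to an element of $E(\check\Sigma)$. The resulting map $\bigoplus_WE(\Sigma_W)\to E(\check\Sigma)$ is an isomorphism.
\end{prop}

The following theorem says that $V$ defines a weakly conformal field theory on Hilbert spaces.

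\begin{theo}\label{theo:segal}
Let $V$ be a strongly rational VOA. For every labelled cobordism $\Sigma$ and every $\xi\in E(\Sigma)$, there is a unique trace class operator
\[
U_\Sigma(\xi):\cH_{\mathrm{in}}\to\cH_{\mathrm{out}}
\]
whose matrix elements between vectors of finite energy are given by $\xi$. These operators have the following properties.
\begin{itemize}
\item[(i)] They are linear in $\xi$, and depend holomorphically on $(\Sigma,\xi)$ in the trace norm.
\item[(ii)] $U_{\Sigma_1\sqcup\Sigma_2}(\xi_1\otimes\xi_2)=U_{\Sigma_1}(\xi_1)\otimes U_{\Sigma_2}(\xi_2)$.
\item[(iii)] $U_{\check\Sigma}(\check\xi)$ is the partial trace of $U_{\Sigma_W}(\xi)$ over $\cH_W$. In particular, composition of cobordisms corresponds to composition of operators.
\item[(iv)] If $V$ is unitary, the scalar products can be taken to be invariant. There are then antilinear isomorphisms $\xi\mapsto\bar\xi$ from $E(\Sigma)$ to $E(\bar\Sigma)$ such that $U_{\bar\Sigma}(\bar\xi)=U_\Sigma(\xi)^*$. Here $\bar\Sigma$ is the conjugate surface, with incoming and outgoing circles exchanged.
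\end{itemize}
\end{theo}

\begin{proof}
By parts (i) and (iii) of Theorem \ref{theo:main}, the series of the components of $\xi$ converges in a projective tensor product of Hilbert spaces. Its factors are the dual of $\cH_W$ for each incoming circle and $\cH_W$ for each outgoing circle. This tensor product maps contractively to the trace class operators from $\cH_{\mathrm{in}}$ to $\cH_{\mathrm{out}}$. This defines $U_\Sigma(\xi)$, and uniqueness follows from density.

In a holomorphic family the components are holomorphic and the convergence is locally uniform, which gives (i). Part (ii) can be checked on vectors of finite energy.

The contraction of a factor $\cH_W$ with its dual is a bounded map on the projective tensor product, and it corresponds to the partial trace. It can therefore be computed component by component, which gives \eqref{eq:sewing}. This proves the first claim of (iii). The second one follows by applying it repeatedly to a disjoint union.

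For (iv), the irreducible modules of $V$ are unitary by \cite{OAI26}, and their invariant scalar products are tame by Theorem \ref{theo:main}(ii). Let $j:W\to W'$ be the antilinear bijection $v\mapsto(v|\cdot)$. Invariance says that $j(a_mv)=(\theta a)_mj(v)$, and the same relation holds for $j^{-1}$. Define $\bar\xi$ by applying $j$ or $j^{-1}$ to each argument and taking the complex conjugate of the value of $\xi$.

The transition functions of $\cV_{\leq d}$ are given by universal expressions, with real coefficients, in the $L_n$ and in the Taylor coefficients of the change of coordinate. Since $\theta$ is antilinear and commutes with the $L_n$, it maps meromorphic sections of $\cV_{\leq d}\otimes\omega$ bijectively to meromorphic sections on the conjugate surface. Hence $\bar\xi$ satisfies \eqref{eq:ward} for the coordinates $\bar\eta_i$. As $\bar\eta_i=1/\eta_i$ on the boundary circles, $\bar\xi\in E(\bar\Sigma)$. The identity $U_{\bar\Sigma}(\bar\xi)=U_\Sigma(\xi)^*$ is the definition of $\bar\xi$.
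\end{proof}

\begin{ex}
Theorem \ref{theo:segal} applies to the simple affine VOAs at positive integer level and to all the Virasoro minimal models, see \cite{DLM97}. The Lee--Yang model has $c=-22/5$, so that $\nu$ has negative square norm for any normalized invariant Hermitian form. Its two irreducible modules nevertheless have Hilbert space completions on which all surfaces act by trace class operators.
\end{ex}

Theorem \ref{theo:main} uses neither rationality nor any result on sewing. So it has the following consequence for logarithmic theories, such as the triplet algebras \cite{AM08}.

\begin{cor}
Let $V$ be a $C_2$-cofinite VOA of CFT type, and let $\xi$ be a conformal block on a parametrized surface. Suppose that some of the points are grouped in pairs which carry mutually contragredient modules. Then the multiple series obtained by contracting these pairs as in \eqref{eq:sewing} converges absolutely. For tame scalar products its sum is of trace class, for any division of the remaining points into incoming and outgoing ones.
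\end{cor}

\begin{proof}
Use dual tame scalar products in each pair. Contractions do not increase the projective tensor norm, so Theorem \ref{theo:main}(iii) applies.
\end{proof}

In particular, we obtain a new proof of the convergence of these series, which was established in \cite{Gui24,GZ24} by means of differential equations.

\section{Segal theories from the Schellekens list}\label{sec:schellekens}

A strongly rational VOA is \textbf{holomorphic} if its only irreducible module is the VOA itself. In this case no labels are needed, and each $E(\Sigma)$ is a line \cite{DGT24}. By Proposition \ref{prop:modular}, sewing is an isomorphism between these lines. Thus Theorem \ref{theo:segal} takes the following form.

\begin{theo}\label{theo:holomorphic}
Every strongly rational holomorphic VOA $V$ defines a chiral Segal CFT on a Hilbert space completion $\cH$ of $V$. Namely, a cobordism $\Sigma$ from $p$ circles to $p'$ circles has a line $E(\Sigma)$ and a linear map $U_\Sigma$ from this line to the trace class operators $\cH^{\otimes p}\to\cH^{\otimes p'}$. These data are holomorphic in $\Sigma$, and they are compatible with disjoint unions and with sewing. The map $U_\Sigma$ is injective if $\Sigma$ has no closed components. If $V$ is unitary, then $\cH$ can be taken to be the completion for the invariant scalar product, and conjugation of surfaces corresponds to taking adjoints.
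\end{theo}

The Moonshine VOA and the Leech lattice VOA are unitary by \cite{DL14}. The remaining 69 VOAs in the list of Schellekens \cite{Sch93} are unitary by \cite[Theorem 5.3]{CGGH23}. Hence we get:

\begin{cor}
The Moonshine VOA and the 70 strongly rational holomorphic VOAs with $c=24$ and non-zero weight-one subspace define unitary chiral Segal CFTs in all genera.
\end{cor}

Theorem \ref{theo:holomorphic} applies equally to any further holomorphic VOA with $c=24$ and $V_1=\{0\}$, should one exist, whether or not it is unitary. We end with a remark on what separates our scalar products from invariant ones.

\begin{rem}\label{rem:unitarity}
Let $V$ be strongly rational, with normalized invariant bilinear form $(\cdot,\cdot)$, and choose a tame scalar product. By Takagi's factorization, $V_n$ has an orthonormal basis with $(e_i,e_j)=s_i\delta_{ij}$ and $s_i>0$. The bilinear form identifies $V$ with $V'$, so Theorem \ref{theo:main}(i) gives $s_i^{\pm1}=e^{o(n)}$. Hence the scalar product for which the vectors $s_i^{-1/2}e_i$ are orthonormal is again tame. It has the form $(\theta\,\cdot,\cdot)$, where $\theta$ is an antilinear involution of $V$ which preserves the grading.

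Thus the Hilbert space can always be chosen to be self-dual for the invariant bilinear form. The VOA is unitary precisely when such a $\theta$ can be chosen to be an antilinear automorphism. For extensions of completely unitary VOAs this is achieved in \cite{CGGH23} by a Perron--Frobenius argument. Whether it is possible for every holomorphic VOA remains open.
\end{rem}

\begin{thebibliography}{CKLW18}

\bibitem[AN03]{AN03} T.~Abe, K.~Nagatomo, Finiteness of conformal blocks over compact Riemann surfaces. Osaka J. Math. 40 (2003).

\bibitem[AM08]{AM08} D.~Adamovi\'c, A.~Milas, On the triplet vertex algebra $\mathcal W(p)$. Adv. Math. 217 (2008).

\bibitem[CC26]{CC26} S.~Carpi, G.~Codogni, Vertex operator algebras, partition functions and Teichm\"uller modular forms. arXiv:2605.26972.

\bibitem[CGGH23]{CGGH23} S.~Carpi, T.~Gaudio, L.~Giorgetti, R.~Hillier, Haploid algebras in $C^*$-tensor categories and the Schellekens list. Commun. Math. Phys. 402 (2023).

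\bibitem[CKLW18]{CKLW18} S.~Carpi, Y.~Kawahigashi, R.~Longo, M.~Weiner, From vertex operator algebras to conformal nets and back. Mem. Amer. Math. Soc. 254 (2018).

\bibitem[DGT24]{DGT24} C.~Damiolini, A.~Gibney, N.~Tarasca, On factorization and vector bundles of conformal blocks from vertex algebras. Ann. Sci. \'Ec. Norm. Sup\'er. 57 (2024).

\bibitem[DLM97]{DLM97} C.~Dong, H.~Li, G.~Mason, Regularity of rational vertex operator algebras. Adv. Math. 132 (1997).

\bibitem[DL14]{DL14} C.~Dong, X.~Lin, Unitary vertex operator algebras. J. Algebra 397 (2014).

\bibitem[FBZ04]{FBZ04} E.~Frenkel, D.~Ben-Zvi, Vertex algebras and algebraic curves. Second edition, Amer. Math. Soc., 2004.

\bibitem[FHL93]{FHL93} I.~Frenkel, Y.-Z.~Huang, J.~Lepowsky, On axiomatic approaches to vertex operator algebras and modules. Mem. Amer. Math. Soc. 104 (1993).

\bibitem[GN03]{GN03} M.~R.~Gaberdiel, A.~Neitzke, Rationality, quasirationality and finite $W$-algebras. Commun. Math. Phys. 238 (2003).

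\bibitem[Gui24]{Gui24} B.~Gui, Convergence of sewing conformal blocks. Commun. Contemp. Math. 26 (2024).

\bibitem[GZ24]{GZ24} B.~Gui, H.~Zhang, Analytic conformal blocks of $C_2$-cofinite vertex operator algebras II: convergence of sewing and higher genus pseudo-$q$-traces. Preprint, 2024.

\bibitem[GKRV21]{GKRV21} C.~Guillarmou, A.~Kupiainen, R.~Rhodes, V.~Vargas, Segal's axioms and bootstrap for Liouville theory. arXiv:2112.14859.

\bibitem[HT26a]{HT26a} A.~G.~Henriques, J.~E.~Tener, A genus zero functorial CFT associated to the vacuum sector of a conformal net. arXiv:2608.24437.

\bibitem[HT26b]{HT26b} Integrable VOAs. arXiv:2612.14770.

\bibitem[Hua99]{Hua99} Y.-Z.~Huang, A functional-analytic theory of vertex (operator) algebras, I. Commun. Math. Phys. 204 (1999).

\bibitem[Hua03]{Hua03} Y.-Z.~Huang, A functional-analytic theory of vertex (operator) algebras, II. Commun. Math. Phys. 242 (2003).

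\bibitem[Hua17]{Hua17} Y.-Z.~Huang, Some open problems in mathematical two-dimensional conformal field theory. Contemp. Math. 695, Amer. Math. Soc., 2017.

\bibitem[Kac01]{Kac01} V.~G.~Kac, Vertex algebras for beginners. Second edition, Amer. Math. Soc., 2001.

\bibitem[OAI26]{OAI26} OpenAI, Strongly rational unitary vertex operator algebras and conformal nets. Preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem[Pos12]{Pos12} H.~Posthuma, The Heisenberg group and conformal field theory. Q. J. Math. 63 (2012).

\bibitem[Sch93]{Sch93} A.~N.~Schellekens, Meromorphic $c=24$ conformal field theories. Commun. Math. Phys. 153 (1993).

\bibitem[Seg04]{Seg04} G.~Segal, The definition of conformal field theory. In: Topology, geometry and quantum field theory, London Math. Soc. Lecture Note Ser. 308, Cambridge Univ. Press, 2004.

\bibitem[Ten17]{Ten17} J.~E.~Tener, Construction of the unitary free fermion Segal CFT. Commun. Math. Phys. 355 (2017).

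\end{thebibliography}

\end{document}
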